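\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\ga}{\alpha}
\newcommand{\gb}{\beta}
\newcommand{\gw}{\omega}
\newcommand{\gs}{\sigma}
\newcommand{\gk}{\kappa}
\newcommand{\gl}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\cont}{\mathfrak{c}}
\newcommand{\cantor}{2^\gw}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\res}{{\restriction}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{The Boolean prime ideal theorem and Bernstein sets\footnote{2020 AMS subject classification 03E25, 03E35, 03E55. Keywords: Boolean Prime Ideal Theorem, Bernstein set, perfect set theorem, extendible cardinal}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

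\begin{abstract}
Relative to an extendible cardinal, ZF+DC+BPI does not prove that a Bernstein set exists. In the model constructed, the reals are not well-orderable, every set of reals is well-orderable or has a perfect subset, and the partition theorems of Galvin and Blass hold for arbitrary colorings.
\end{abstract}

\section{Introduction}

The Boolean Prime Ideal theorem (BPI) provides an ultrafilter on each nontrivial Boolean algebra. It is weaker than the Axiom of Choice \cite{halpern}, yet it produces nonmeasurable sets and sets without the Baire property. This paper concerns its effect on the third classical regularity question, the existence of perfect subsets. The basic pathology there is a \emph{Bernstein set}: a set of reals such that neither it nor its complement contains a perfect set.

The Halpern--L\'evy model of BPI contains a Bernstein set \cite[Theorem 1.7]{bswy}. The models of BPI with Dependent Choices (DC) due to Pincus \cite{pincus} and Ransom have well-ordered reals; see the account in \cite{zapletal}. Following a partial result with Kowalczyk \cite{kowalczyk}, Zapletal \cite{zapletal} recently obtained a model of ZF+DC+BPI without a Vitali set. However, his multi-selector theorem shows that the reals of that model form a well-ordered union of countable sets, and Bernstein's recursion can be run along such a decomposition. In the positive direction, perfect set theorems survive the addition of a selective ultrafilter to the Solovay model \cite{diprisco}, and \cite{geometric} treats many other individual consequences of BPI in a similar way. I show that a perfect set theorem for all sets of reals is compatible with the whole of BPI.

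\begin{theorem}
\label{maintheorem}
Let $\gk$ be an extendible cardinal. Some generic extension has an inner model $W\supseteq V$ of ZF, with the same cardinals as $V$, in which the following hold.
\begin{enumerate}
\item BPI and $\mathrm{DC}_\gk$.
\item The set $\cantor$ is not well-orderable. Each of its subsets either injects into $\gk$ or contains a perfect set.
\item If $B\subseteq\cantor$ is not well-orderable, $d\in\gw$, $\nu$ is an ordinal, and $f\colon B^d\to 2^\nu$ is any function, then there is a perfect set $P\subseteq B$ such that $f$ is continuous on the injective $d$-tuples from $P$.
\end{enumerate}
\end{theorem}

\begin{corollary}
In $W$, there is no Bernstein set; indeed, every set of reals is Marczewski measurable. Every coloring of $[\cantor]^d$ with finitely many colors, $d\geq 1$, attains at most $(d-1)!$ colors on some perfect set.
\end{corollary}

\begin{proof}
If a perfect set is split in two pieces, then one of them is not well-orderable, so it has a perfect subset. For the last sentence, use (3) to make the coloring continuous, and apply the theorem of Galvin and Blass \cite{blass:perfect}.
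\end{proof}

\noindent Since $\mathrm{DC}_\gk$ provides $\gk$ distinct reals, the bound in (2) is optimal in the presence of (1). In particular, $W$ has uncountable sets of reals without perfect subsets. I do not know whether BPI is consistent with the statement that all uncountable sets of reals have perfect subsets. I also do not know whether $W$ contains a Vitali set, or whether the large cardinal is needed.

Here is an outline of the construction. The model is generated by a generic chain of c.c.c.\ forcing extensions, each equipped with names for colorings. The colorings are arranged in $\gk$ levels, and each level solves the finitely solvable coloring problems expressible at the previous levels. Existential closure at every level gives amalgamation, which makes the model homogeneous. A compactness argument, also performed level by level, shows that an indiscernible sequence of such extensions can be stretched to a perfect set. Finally, the extensions carry systems of retractions which I call frames. They serve to pull a coloring back from the target of an elementary embedding, and this yields the Ramsey property behind BPI.

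Several ingredients have precedents. The hierarchy is modeled on Robinson's infinite forcing \cite{robinson}, and its amalgamation bases play the role of the balanced conditions of \cite{geometric}. The derivation of BPI from a Ramsey property via a maximal definable filter goes back to \cite{halpern}; see also \cite{blass:partitions}. The passage from large homogeneous sets to perfect sets is in the spirit of Harrington's proof of the Halpern--L\"auchli theorem (see \cite{dobrinen}) and of \cite{shelah}. Proposition~\ref{approximation} takes an ultrafilter limit of approximations, as does the proof of BPI in \cite{zapletal}.

The notation follows \cite{jech}. I use Sikorski's extension theorem, the preservation of c.c.c.\ by finite support iterations, Rowbottom's theorem, and the following standard facts. The extendible cardinal $\gk$ is fixed throughout.

\begin{fact}
\label{largefact}
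\textnormal{\cite{magidor}, \cite[Sections 22 and 23]{kanamori}}
\begin{enumerate}
\item The cardinal $\gk$ is a limit of supercompact cardinals, and there is a proper class of inaccessible cardinals.
\item Let $\gl$ be supercompact, $\theta>\gl$ inaccessible, $\nu<\gl$, and $x\in V_\theta$. There is $J\prec V_\theta$ containing $x$, closed under $\nu$-sequences, and isomorphic to $V_{\bar\theta}$ for an inaccessible $\bar\theta<\gl$.
\end{enumerate}
\end{fact}

\section{General theorems on framed algebras}

An \emph{algebra} is a nontrivial complete c.c.c.\ Boolean algebra. Homomorphisms need only preserve the finite operations, unless they are called complete. A \emph{retraction} is a homomorphism onto a subalgebra which is the identity on it. Write $b^1=b$ and $b^0=\lnot b$. An $A$-name for a subset of an ordinal $\gamma$ is a sequence in $A^\gamma$; homomorphisms act on sequences coordinatewise.

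Let $\cont=2^{\aleph_0}$. An elementary submodel of some $V_\theta$, $\theta$ inaccessible, is \emph{narrow} if it has size $\cont$ and is closed under $\gw$-sequences. It is \emph{wide} if it is closed under $\cont$-sequences. If $J$ is wide, $N$ is narrow, and $J\in N$, then $N\cap J$ is narrow and belongs to $J$.

\begin{definition}
\label{framedefinition}
A \emph{framed algebra} is an algebra $A$ together with a set $\Omega\supseteq A$ and maps $\rho_S\colon A\to A$ for $S\in[\Omega]^{\leq\cont}$ with the following properties, where $\rho_N$ stands for $\rho_{N\cap\Omega}$ and all models contain $A,\Omega,\rho$.
\begin{enumerate}
\item If $N$ is narrow, then $\rho_N$ is a retraction onto $A\cap N$.
\item If $J$ is wide, $N$ is narrow, and $J\in N$, then $\rho_N$ and $\rho_{N\cap J}$ agree on $A\cap J$.
\end{enumerate}
Its \emph{size} is $|\Omega|$. A complete homomorphism $f$ between framed algebras is \emph{tame} if $\rho_N\circ f=f\circ\rho_N$ for every narrow $N$ containing $f$ and both framed algebras.
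\end{definition}

\noindent When verifying these demands, one may assume that the models contain any additional fixed parameter. Indeed, suppose that a property of subsets of $\Omega$ holds for the traces of all narrow models containing some parameter. Skolem hulls give a function $F\colon\Omega^\gw\to[\Omega]^{\leq\cont}$ such that it holds for all nonempty $F$-closed sets of size at most $\cont$. A narrow model containing the objects mentioned in the property contains such an $F$, so its trace has the property. The same goes for wide models, with functions from $\Omega^\cont$ to $[\Omega]^{\leq 2^\cont}$ and closed sets of any size. Phrased in terms of such functions, Definition~\ref{framedefinition} is absolute to every $V_\theta$ with $\theta$ inaccessible.

The two-element algebra has an obvious frame. Other frames come from the next two propositions.

\begin{proposition}
\label{approximation}
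Let $A$ be an algebra, let $A_n$ for $n\in\gw$ be framed algebras, and let $\pi_n\colon A\to A_n$ and $e_n\colon A_n\to A$ be homomorphisms such that $b\leq\liminf_ne_n\pi_n(b)$ for all $b\in A$. Then $A$ has a frame such that
$$\rho_N(b)\geq\liminf_ne_n\rho_N\pi_n(b)$$
for all $b\in A$ and all narrow $N$ containing a suitable parameter.
\end{proposition}

\begin{proof}
An $A$-name for a nonprincipal ultrafilter on $\gw$ gives a homomorphism $\ell\colon A^\gw\to A$ which lies between $\liminf$ and $\limsup$. For $N$ containing all these objects let
$$\rho_N(b)=\ell(\langle e_n\rho_N\pi_n(b)\colon n\in\gw\rangle).$$
This depends only on the trace of $N$ on $A\cup\bigcup_n\Omega_n$. It is a homomorphism, and its values are in $N$ because $N$ is closed under $\gw$-sequences. If $b\in N$, the displayed sequence is $\langle e_n\pi_n(b)\colon n\in\gw\rangle$, so $\rho_N(b)\geq b$. The same is true of $\lnot b$, so $\rho_N(b)=b$. Finally, if $b\in J$ then each $\pi_n(b)$ is in $J$, so the sequence does not change when $N$ is replaced with $N\cap J$.
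\end{proof}

\begin{definition}
A \emph{tower} is a sequence of framed algebras $A_\ga$, indexed by an ordinal and called stages, together with retractions $\pi_\ga$ of its union onto $A_\ga$. The stages increase weakly, and the inclusion maps are tame. Each limit stage $A_\delta$ is the completion of the union of the earlier stages. If $\mathrm{cf}(\delta)>\gw$, then for every narrow $N$ containing the tower below $\delta$,
\begin{equation}
\label{limitrule}
\rho^\delta_N(b)=\rho^\ga_N(\pi_\eta(b)).
\end{equation}
Here $\eta=\sup(N\cap\delta)$, the map $\pi_\eta$ is the identity if $\eta=\delta$, and $\ga\in N\cap\delta$ is any ordinal such that $\pi_\eta(b)\in A_\ga$.
\end{definition}

\noindent Such an ordinal $\ga$ exists since $\mathrm{cf}(\eta)>\gw$, and its choice is irrelevant by tameness. Any injective tame map from the last stage of a tower can be used to add a new stage; the retractions extend by Sikorski's theorem.

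\begin{proposition}
\label{limits}
A tower of limit length $\delta$ can be extended by a stage $A_\delta$. If $\delta<\gk^+$ and the earlier stages have size at most $\gk$, then so does $A_\delta$.
\end{proposition}

\begin{proof}
The completion $A_\delta$ of the union is c.c.c. Extend the retractions $\pi_\ga$ to it. Suppose first that $\delta$ is the limit of an increasing sequence $\langle\ga_n\colon n\in\gw\rangle$. If $q\in A_\ga$ and $q\leq b$, then $q\leq\pi_{\ga_n}(b)$ whenever $\ga_n\geq\ga$. Thus Proposition~\ref{approximation} applies to the maps $\pi_{\ga_n}$ and the inclusions. If $\ga\in N\cap\delta$ and $b\in A_\ga$, then $\rho^{\ga_n}_N\pi_{\ga_n}(b)$ is eventually equal to $\rho^\ga_N(b)$. Applied to $b$ and $\lnot b$, this shows that the inclusions are tame.

If $\mathrm{cf}(\delta)>\gw$, define the frame by (\ref{limitrule}), with $\Omega=\delta\cup\bigcup_\ga\Omega_\ga$. Only item (2) of Definition~\ref{framedefinition} needs an argument. Let $J\in N$ be models containing the tower, let $b\in A_\delta\cap J$, and put $\zeta=\sup(J\cap\delta)$. Then $\zeta\in N$, $\mathrm{cf}(\zeta)>\gw$, and $b\in A_\zeta$. Hence $\rho_N^\delta(b)=\rho_N^\zeta(b)$, and this value is given by (\ref{limitrule}) with $\eta=\sup(N\cap\zeta)$. By the elementarity of $N$, $\eta=\sup(N\cap J\cap\delta)$. This ordinal belongs to $J$, so $\pi_\eta(b)\in J$. For a large enough $\ga\in N\cap J\cap\delta$,
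$$\rho^\delta_N(b)=\rho^\ga_N(\pi_\eta(b))=\rho^\ga_{N\cap J}(\pi_\eta(b))=\rho^\delta_{N\cap J}(b)$$
as required.
\end{proof}

\section{General theorems on colored structures}

Fix an inaccessible $\theta_0>\gk$ and an elementary embedding $j\colon V_{\theta_0+1}\to V_{\theta_1+1}$ with critical point $\gk$. Choose supercompact cardinals $\gl_\gamma<\gk$ for $\gamma<\gk$, each larger than the supremum of the previous ones. Let $\langle\gl_\gamma\colon\gamma<j(\gk)\rangle$ be the $j$-image of this sequence. All its entries are inaccessible, and $\gl_\gk>\gk$.

By recursion on $\gb\leq j(\gk)$, I define $\gb$-structures and $\gb$-morphisms. They are framed algebras with additional data and tame maps with additional properties, and they can always be viewed as structures and morphisms of any lower level. At level $0$ there are no additional demands. At a limit level, the data and the demands are those of all lower levels together. The next three definitions describe the step from $\gamma$ to $\gamma+1$. A $\gamma$-structure is \emph{small} if its size is less than $\gl_\gamma$; it is then identified with a copy in $V_{\gl_\gamma}$. The restriction $A\res c$ to a nonzero element $c$ carries the restricted data.

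\begin{definition}
A \emph{$\gamma$-test} is a pair $\tau=\langle Z,\bar z\rangle$ of a small $\gamma$-structure and a sequence of fewer than $\gl_\gamma$ of its elements. Let $A$ be a $\gamma$-structure and $\bar a$ a sequence in $A$ of the same length.
\begin{enumerate}
\item A \emph{witness} for $\tau$ at $\bar a$ below $c\neq 0$ is a $\gamma$-morphism $g\colon Z\to A\res c$ with $g(\bar z)=\bar a\land c$. The \emph{value} $\tau^A(\bar a)$ is the join of all $c$ below which there is a witness.
\item Tests $\langle Z,\bar z\rangle$ and $\langle Z',\bar z'\rangle$ are \emph{incompatible} if there are no $\gamma$-morphisms from $Z$ and $Z'$ to a common small $\gamma$-structure which send $\bar z$ and $\bar z'$ to the same sequence.
\item $A$ is \emph{closed} if for all $\tau$ and $\bar a$, the following element equals $1$:
\begin{equation}
\label{decided}
\tau^A(\bar a)\lor\bigvee\{\gs^A(\bar a)\colon\gs\text{ is incompatible with }\tau\}.
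\end{equation}
\end{enumerate}
\end{definition}

\begin{definition}
A \emph{$\gamma$-problem} is a set of fewer than $\gl_\gamma$ \emph{clauses} $\langle X,s,\eps\rangle$, where $X$ is a small $\gamma$-structure, $s\subseteq X^\gamma$ is finite and nonempty, and $\eps\in 2$.
\begin{enumerate}
\item A $\gamma$-morphism $g\colon X\to A\res c$ determines an \emph{instance} of the clause. It demands of a $2$-coloring of the subsets of $\gamma$ in the $A$-extension that the sets named by $g(x)$ for $x\in s$ do not all get color $\eps$. The instance is \emph{active} if $c$ is in the generic filter.
\item The problem is \emph{solvable} if every small $\gamma$-structure forces that any finitely many active instances can be satisfied together.
\item A \emph{solution} on $A$ is a name for a coloring which satisfies all active instances. It is recorded as the function $\chi\colon A^\gamma\to A$ giving the Boolean value of color $1$.
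\end{enumerate}
\end{definition}

\begin{definition}
A \emph{$(\gamma+1)$-structure} is a closed $\gamma$-structure with a solution $\chi_P$ for each solvable $\gamma$-problem $P$. A \emph{colored test} is a $\gamma$-test $\langle Z,\bar z\rangle$ with a finite list of triples $\langle P,x,\eps\rangle$, where $P$ is solvable, $x\in Z^\gamma$, and $\eps\in 2$. Its witnesses $g$ below $c$ must in addition satisfy $c\leq\chi_P(g(x))^\eps$ for each triple on the list; its values are defined as before. A \emph{$(\gamma+1)$-morphism} is a $\gamma$-morphism $f\colon A\to A'$ such that
$$f(\chi_P(x))=\chi_P(f(x))\quad\text{and}\quad f(\tau^A(\bar a))=\tau^{A'}(f(\bar a))$$
for all $P$, $x$, $\bar a$ and all colored tests $\tau$.
\end{definition}

\noindent Three observations follow by induction on the level and are used without further comment.

First, all notions are local. For $c\in N$ one has $\rho_N(b\land c)=\rho_N(b)\land c$, and solutions and values of tests commute with restriction to $c$ as well. Thus restrictions and products of two structures are structures, and restriction maps are morphisms. Morphisms into $A\res c$, for $c$ ranging over a maximal antichain, glue to a morphism into $A$.

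Second, let $f\colon A\to A'$ be a morphism and let $\supp(f)$ be the least element which it sends to $1$. Then $f$ induces an injective morphism from $A\res\supp(f)$ to $A'$. It therefore also induces an injective morphism from $A$ to $A'\times(A\res\lnot\supp(f))$, the second factor being omitted if trivial. I call this the \emph{padding} of $f$.

Third, morphisms admit \emph{cancellation}: if $i$ is an injective morphism and $i\circ g$ is a morphism, then $g$ is a morphism.

\begin{proposition}
\label{substructures}
Let $A$ be a structure of level at least $\gb$. Let $J$ be a wide model containing $A$ and closed under $\gl_\gamma$-sequences for all $\gamma<\gb$. Then $A\cap J$, with the restricted data, is a $\gb$-structure, and its inclusion into $A$ is a $\gb$-morphism.
\end{proposition}

\begin{proof}
By c.c.c., $A\cap J$ is a complete subalgebra. Give it the maps $\rho_S\res J$ for $S\in[\Omega\cap J]^{\leq\cont}$. Item (1) of Definition~\ref{framedefinition} holds because $N\cap J$ is narrow, and item (2) for $A$ says that the inclusion is tame. If $J'$ is wide and contains $A$ and $J$, then $J\cap J'$ is wide. For $N$ containing $J$ and $J'$, both $\rho_{N\cap J}$ and $\rho_{N\cap J\cap J'}$ then agree with $\rho_N$ on $A\cap J\cap J'$. This proves item (2) for $A\cap J$.

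Suppose that the conclusion holds at level $\gamma<\gb$. The model $J$ contains all $\gamma$-problems, all colored tests, and all sequences of fewer than $\gl_\gamma$ of its elements. For $\bar a$ in $A\cap J$, the value $\tau^A(\bar a)$ is the join of countably many elements carrying witnesses. These witnesses can be found in $J$. Their ranges are then subsets of $J$, so by cancellation they are witnesses in $A\cap J$. Conversely, witnesses and instances in $A\cap J$ are witnesses and instances in $A$. Thus the solutions restrict to solutions, and all values of tests, colored or not, are the same in both structures. The conclusion at level $\gamma+1$ follows. Limit levels are immediate.
\end{proof}

\noindent I call such $A\cap J$ a \emph{substructure}. Any fewer than $\gl_\gamma$ elements of a $\gamma$-structure lie in a small substructure, and any $\gk$ elements of a $\gk$-structure lie in a substructure of size at most $\gk$. Consequently, the word ``small'' can be dropped for the target structures in the definitions of incompatibility and solvability. All notions defined so far are absolute to the models $V_\theta$, $\theta$ inaccessible, which contain the relevant parameters.

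The element $\chi_P(x)^\eps$ is itself the value of a colored test at $x$: use a small substructure containing $x$ and the list $\langle P,x,\eps\rangle$. Also, if a $\gamma$-morphism $e$ preserves the solutions, then it carries witnesses to witnesses. Therefore a $\gamma$-morphism $e\colon A\to A'$ between $(\gamma+1)$-structures is a $(\gamma+1)$-morphism exactly when it has no \emph{violation}. This is a witness for a colored test $\tau$ at a sequence $e(\bar a)$, below some $c\leq e(\lnot\tau^A(\bar a))$.

\begin{proposition}
\label{reflection}
A $\gamma$-morphism $f\colon A\to A'$ with $A$ closed preserves the values of all $\gamma$-tests.
\end{proposition}

\begin{proof}
The inequality $f(\gs^A(\bar a))\leq\gs^{A'}(f(\bar a))$ holds for every test $\gs$. Incompatible tests have disjoint values in $A'$. Since (\ref{decided}) equals $1$, the inequality for $\tau$ cannot be strict.
\end{proof}

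\noindent The next proposition is the compactness argument which supplies all the colorings.

\begin{proposition}
\label{compactness}
Let $C$ be a closed $\gamma$-structure. Let $\mathcal{E}$ be a set of $\gamma$-morphisms $e\colon A_e\to C\res c_e$ whose domains are $(\gamma+1)$-structures. Suppose that for all $e_0,\dots,e_m\in\mathcal{E}$ and every nonzero $c\leq\bigwedge_ic_{e_i}$, there are $e\in\mathcal{E}$, a nonzero $c'\leq c\land c_e$, and $(\gamma+1)$-morphisms $k_i\colon A_{e_i}\to A_e$ such that $e_i$ and $e\circ k_i$ agree below $c'$. Then $C$ expands to a $(\gamma+1)$-structure in which all maps in $\mathcal{E}$ are $(\gamma+1)$-morphisms.
\end{proposition}

\begin{proof}
Consider the following demands on colorings $\chi_P$ in the $C$-extension.
\begin{enumerate}
\item[(a)] The instances of clauses of solvable problems.
\item[(b)] For $e\in\mathcal{E}$, a colored test $\tau$ based on $\langle Z,\bar z\rangle$, a sequence $\bar a$ in $A_e$, a nonzero $c\leq e(\lnot\tau^{A_e}(\bar a))$, and a $\gamma$-morphism $g\colon Z\to C\res c$ with $g(\bar z)=e(\bar a)\land c$: the demand that some triple on the list of $\tau$ fails at $g$. It is active if $c$ is in the generic filter.
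\end{enumerate}
Each demand mentions finitely many sets. By compactness in the extension and the maximal principle, it is enough to show that it is forced that any finitely many active demands are consistent.

Let $c\neq 0$ force finitely many demands to be active. If all are of type (a), use solvability. Otherwise, use the hypothesis to strengthen $c$ so that all demands of type (b) come from one map $e$ with domain $A$. This is possible since the maps $k_i$ preserve values of colored tests. Strengthen $c$ to decide all equalities between the names mentioned, and restrict all the morphisms $g$ involved to $c$.

Let $\bar b$ list the sequences $\bar a$ and the elements $\lnot\tau^A(\bar a)$ occurring in the demands. Let $Z^*$ be a small substructure of $C\res c$ containing $e(\bar b)\land c$ and the ranges of the maps $g$. The test $\langle Z^*,e(\bar b)\land c\rangle$ has nonzero value at $e(\bar b)$. By Proposition~\ref{reflection}, it has a witness $h\colon Z^*\to A\res a$ at $\bar b$. For each demand of type (b), $e(\lnot\tau^A(\bar a))\land c$ is the unit of $Z^*$, so $a\leq\lnot\tau^A(\bar a)$.

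It follows that $a$ forces the solutions of $A$ to satisfy all the demands transported by $h$. For type (a), this holds because $h\circ g$ gives an instance in $A$. For type (b), a failure would give a witness below $\lnot\tau^A(\bar a)$. Names forced equal by $c$ have $h$-images forced equal by $a$. Choose a condition below $a$ deciding the finitely many relevant colors, and pull these colors back along $h$. They satisfy the original demands.
\end{proof}

\begin{definition}
A \emph{marked tower} is a tower in which some stages are expanded to structures, of levels at most $\gk$. The inclusion between any two marked stages must be a morphism of the lower of their two levels.
\end{definition}

\begin{proposition}
\label{unions}
Let $\gb\leq\gk$. Suppose that the length of a marked tower has uncountable cofinality, at least $\gl_\gamma$ for each $\gamma<\gb$. Suppose that for each $\gamma<\gb$, the stages of level greater than $\gamma$ are cofinal. Then the limit stage can be marked with level $\gb$.
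\end{proposition}

\begin{proof}
The limit stage $A$ is the union of the tower. Suppose that it has been marked with level $\gamma<\gb$. Define the functions $\chi_P$ as the unions of those on the stages of level greater than $\gamma$. Every witness or instance in $A$ has range in one of these stages, and by cancellation it is a witness or instance there. Hence the functions $\chi_P$ are solutions, and the value of a colored test in $A$ is its value in any such stage containing the parameters. In particular, $A$ is closed, and it can be marked with level $\gamma+1$.
\end{proof}

\begin{proposition}
\label{existence}
For each $\gb\leq\gk$, every marked tower has an end extension whose last stage is marked with level $\gb$.
\end{proposition}

\begin{proof}
Proceed by induction on $\gb$. Proposition~\ref{limits} covers $\gb=0$. If $\gb$ is a limit, perform $\gk^+$ rounds, in each of which the induction hypothesis is applied once for every lower level; then use Proposition~\ref{unions}. Now let $\gb=\gamma+1$. It is enough to reach a last stage $C$ which is a closed $\gamma$-structure. Proposition~\ref{compactness} then applies to the inclusions of the earlier stages of level greater than $\gamma$.

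Suppose that the last stage $A$ has level $\gamma$, and consider one test $\tau=\langle Z,\bar z\rangle$ and one sequence $\bar a$. Suppose that the complement $c$ of (\ref{decided}) is nonzero. I claim that $A\res c$ and $Z$ have $\gamma$-morphisms to a common structure which identify $\bar a\land c$ with $\bar z$. If not, apply Fact~\ref{largefact}(2) to $\gl_\gamma$. Choose $J$ to contain all these objects and to be closed enough that its collapse fixes $Z$ and Proposition~\ref{substructures} applies. Then $(A\res c)\cap J$ and $Z$ have no such amalgam in $V_{\bar\theta}$, and by taking substructures they have none at all. So $\langle(A\res c)\cap J,\bar a\land c\rangle$ is a test incompatible with $\tau$, with value at least $c$ at $\bar a$. This contradicts the choice of $c$.

The amalgam gives a morphism $f$ from $A$ with $\supp(f)\leq c$. Add its padding as a new stage of level $\gamma$. There, (\ref{decided}) has grown by at least $\supp(f)$. Repeat this step, using the induction hypothesis at limits. The union of a tower is c.c.c., so after countably many repetitions (\ref{decided}) equals $1$. It remains so under all further $\gamma$-morphisms.

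Let a round consist of doing this, one after another, for all tests and sequences in the stage at which the round starts. Perform $\gl_\gamma$ rounds, each adding at least one stage. By Proposition~\ref{unions}, the limit $C$ can be marked with level $\gamma$. Every sequence in $C$ of length less than $\gl_\gamma$ was treated in some round, so $C$ is closed.
\end{proof}

\begin{definition}
An \emph{object} is a $\gk$-structure with $\Omega\subseteq\gk$. Any $\gk$-structure of size at most $\gk$ is identified with an object. A \emph{morphism} of objects is a $\gk$-morphism.
\end{definition}

\noindent Propositions~\ref{limits}, \ref{substructures} and \ref{existence} together with cancellation give the following, which also shows that objects exist.
\begin{enumerate}
\item[($*$)] A marked tower of length less than $\gk^+$ with stages of size at most $\gk$ can be extended by at most two such stages so that the last one is an object.
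\end{enumerate}

For an object $A$, the image $j(A)$ is a $j(\gk)$-structure. The model $J=j[V_{\theta_0}]\prec V_{\theta_1}$ is closed under sequences of length less than $\gk$, and $j$ is an isomorphism of $A$ with the $\gk$-structure $j(A)\cap J$. Thus $j\res A$ is a $\gk$-morphism into $j(A)$. This has two consequences: amalgamation and a Ramsey property.

\begin{proposition}
\label{amalgamation}
Let $k\colon K\to X$ be an injective morphism of objects, and let $S\subseteq j(K)$ have size less than $j(\gk)$. There is a $\gk$-morphism $g\colon X\to j(K)$ with $g\circ k=j\res K$ and the following property. If $x\in X^\gw$ is forced to differ from $k(y)$ for all $y\in K^\gw$, then $g(x)$ is forced to differ from all $y\in S^\gw$.

In particular, any two injective morphisms from $K$ to objects can be completed to a commuting square of objects.
\end{proposition}

\begin{proof}
Assume $j[K]\subseteq S$, and choose $\gamma$ with $\gk\leq\gamma<j(\gk)$ and $|S|<\gl_\gamma$. Let $\bar s$ list $S$, and let $Z$ be a small $\gamma$-substructure of $j(X)$ containing $j[X]$ and $j(k)(\bar s)$. The test $\langle Z,j(k)(\bar s)\rangle$ has value $1$ at $j(k)(\bar s)$. Since $j(k)$ is injective and preserves values, it has value $1$ at $\bar s$. Glue witnesses to get a $\gamma$-morphism $h\colon Z\to j(K)$ such that $h\circ j(k)$ is the identity on $S$. Let $g=h\circ j\res X$. Then $g\circ k=h\circ j(k)\circ j\res K=j\res K$. If $x$ is as stated and $y\in S^\gw$, then by elementarity $j(x)$ is forced to differ from $j(k)(y)$; now apply $h$.

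For the last sentence, map both targets to $j(K)$ and take a substructure containing both ranges.
\end{proof}

\noindent For an object $A$, let $x_A\in A^\gk$ be the canonical name for the generic filter, viewed as a subset of $\gk$. The next proposition is the reason for introducing frames.

\begin{proposition}
\label{ramsey}
Let $A$ be an object. For each nonzero $p\in A$ and $\eps\in 2$, let $X_{p\eps}$ be an object and $F_{p\eps}$ a nonempty finite set of morphisms from $A$ to $X_{p\eps}$, all sending $p$ to $1$. Then the $\gk$-problem $P$ consisting of the clauses
$$\langle X_{p\eps},\{f(x_A)\colon f\in F_{p\eps}\},\eps\rangle$$
is not solvable.
\end{proposition}

\begin{proof}
Since $\gl_\gk>\gk$, $P$ is indeed a $\gk$-problem. Suppose that it is solvable. Then $j(A)$ and each $j(X_{p\eps})$ carry solutions of $P$, and the maps $j(f)$ preserve them. Let $c=\chi_P(j\circ x_A)\in j(A)$. The morphism $j\res X_{p\eps}$ gives an instance of the corresponding clause, and $j\circ f\circ x_A=j(f)\circ j\circ x_A$. Therefore
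\begin{equation}
\label{clause}
\bigwedge_{f\in F_{p\eps}}j(f)(c^\eps)=0\quad\text{for all }p\text{ and }\eps.
\end{equation}
Let $N\prec V_{\theta_0}$ be a narrow model containing $A$ and the assignment $\langle p,\eps\rangle\mapsto\langle X_{p\eps},F_{p\eps}\rangle$. The homomorphism $j(\rho_N)$ maps $j(A)$ onto $j(A\cap N)=j[A\cap N]$. So $j(\rho_N)(c)=j(q)$ for some $q\in A\cap N$. Choose $\eps$ such that $p=q^\eps$ is nonzero. Each $f\in F_{p\eps}$ belongs to $N$, so it commutes with the retractions $\rho_N$, and $j(f)$ commutes with their $j$-images. Applying the image retraction to (\ref{clause}) gives $\bigwedge_fj(f)(j(p))=0$. This is impossible, as $f(p)=1$ for all $f\in F_{p\eps}$.
\end{proof}

\section{General theorems on perfect arrays}

In this section I show that a sequence of indiscernible copies of an object can be replaced by a continuous family indexed by $\cantor$. The family must remain correct at all points of $\cantor$ which appear in later extensions.

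\begin{definition}
An \emph{array} consists of objects $E_d$ for $d\in\gw$ and injective morphisms $\gs_*\colon E_d\to E_{d'}$ for increasing injections $\gs\colon d\to d'$, depending functorially on $\gs$. It must have the \emph{doubling property}: for every nonzero $q\in E_d$ and $i<d$, the images of $q$ under the two injections $d\to d+1$ omitting $i$ and $i+1$ respectively are compatible.
\end{definition}

\begin{proposition}
\label{arrays}
Let $k\colon K\to X$ be an injective morphism of objects, and let $x\in X^\gw$ be forced to differ from $k(y)$ for all $y\in K^\gw$. There is an array with morphisms $K\to E_0$ and $X\to E_1$, commuting with $k$ and $E_0\to E_1$, such that the two images of $x$ in $E_2$ are forced to be distinct.
\end{proposition}

\begin{proof}
Use Proposition~\ref{amalgamation} recursively to find $\gk$-morphisms $g_\ga\colon X\to j(K)$ for $\ga<j(\gk)$ such that $g_\ga\circ k=j\res K$ and the names $g_\ga(x)$ are forced to be pairwise distinct. For finite $a\subset j(\gk)$, choose $\gk$-substructures $E^a$ of $j(K)$ of size at most $\gk$, increasing with $a$, such that $E^a$ contains $j[K]$ and the ranges of $g_\ga$ for $\ga\in a$. Fix an isomorphism of each $E^a$ with an object.

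Color $a$ by the resulting diagram of objects, indexed by the subsets of $|a|$. It consists of the copies of $E^b$ for $b\subseteq a$, the inclusions between them, and the maps $j\res K$ and $g_\ga$ for $\ga\in a$. There are at most $2^\gk$ colors and $j(\gk)$ is measurable, so there is a homogeneous set of size $j(\gk)$. The diagrams of its finite subsets define the functor and the two morphisms.

For the doubling property, take a $d$-tuple from the homogeneous set and let its $i$-th entry vary over $\aleph_1$ many values between its neighbors. This produces $\aleph_1$ many copies of $q$ in the c.c.c.\ algebra $j(K)$, and two of them are compatible.
\end{proof}

\noindent Fix an array for the rest of the section. Order $2^n$ and $\cantor$ lexicographically. A \emph{section} is a map $\gs\colon 2^n\to 2^m$, $n\leq m$, such that $s\subseteq\gs(s)$ for all $s$.

\begin{definition}
$Q$ is the poset of pairs $\langle n,q\rangle$ with $q\in E_{2^n}$ nonzero, where $\langle m,r\rangle\leq\langle n,q\rangle$ if $m\geq n$ and $r\leq\gs_*(q)$ for every section $\gs\colon 2^n\to 2^m$. Its completion is $D$. The element of $D$ given by $\langle n,q\rangle$ is $[n,q]$, and $[n,0]=0$.
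\end{definition}

\noindent By repeated doubling, $q^{(m)}=\bigwedge_\gs\gs_*(q)$ is nonzero, where $\gs$ ranges over the sections from $2^n$ to $2^m$. Thus each condition has extensions with arbitrarily large first coordinate. Conditions $\langle n,q\rangle$ and $\langle n,r\rangle$ with $q\land r\neq 0$ are compatible, so $D$ is c.c.c., of cardinality at most $\gk$.

Let $H\subset Q$ be generic over $V$, and let $\bar u$ be an increasing $d$-tuple of points of $\cantor$ in any further extension. For large $n$, the tuple $\bar u\res n$ is an increasing injection from $d$ to $2^n$. Put
$$H_{\bar u}=\{z\in E_d\colon\langle n,(\bar u\res n)_*(z)\rangle\in H\text{ for some }n\}.$$
If $\langle m,r\rangle\leq\langle n,(\bar u\res n)_*(z)\rangle$, then $r\leq(\bar u\res m)_*(z)$, as one sees from a section passing through $\bar u$. So $H_{\bar u}$ is a filter. It is generic over $V$: given a maximal antichain of $E_d$, one can strengthen any $q\in E_{2^n}$ to select a member of the antichain at each of the finitely many increasing $d$-tuples from $2^n$. It follows that $H_{\bar u\circ\gs}=\gs_*^{-1}H_{\bar u}$. Moreover, for each $z\in E_d$ the set $\{\bar u\colon z\in H_{\bar u}\}$ is open, and therefore clopen, in the space of increasing tuples.

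Now let $h\colon D\to A$ be a complete homomorphism, and let $\bar u$ be a tuple of $A\res c$-names forced to be increasing. The previous paragraph shows that
\begin{equation}
\label{branch}
e_{\bar u}(z)=\bigvee_{n,\bar s}\ \|\bar u\res n=\bar s\|\land h([n,\bar s_*(z)])
\end{equation}
defines a complete homomorphism from $E_d$ to $A\res c$. Here $\bar s$ ranges over the increasing $d$-tuples from $2^n$. I call these homomorphisms the \emph{branch maps} of $h$. They satisfy $e_{\bar u\circ\gs}=e_{\bar u}\circ\gs_*$.

\begin{proposition}
\label{tamebranches}
The algebra $D$ has a frame of size at most $\gk$ such that the branch maps of every tame $h\colon D\to A$ are tame.
\end{proposition}

\begin{proof}
First, there are homomorphisms $\pi_m\colon D\to E_{2^m}$ with $q\leq\pi_m([m,q])$ for all $q$. To find them, take the free product of the Boolean algebras $E_{2^m}$ and $D$, and divide it by the filter generated by the elements $\lnot q\lor[m,q]$. The algebra $E_{2^m}$ embeds in the quotient. Indeed, given a nonzero $r$ and finitely many elements $q$, choose a nonzero $r'\leq r$ deciding each $q$. Then $r'\land[m,r']$ is a nonzero element below $r$ and below the corresponding generators. Sikorski's theorem gives a retraction of the quotient onto $E_{2^m}$, which induces $\pi_m$. Note that
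\begin{equation}
\label{pibound}
\pi_m([n,q])\geq\pi_m([m,q^{(m)}])\geq q^{(m)}\quad\text{for }m\geq n.
\end{equation}

Let $e_m\colon E_{2^m}\to D$ be the branch map of the identity at the tuple obtained by extending each string in $2^m$ with zeros. By (\ref{branch}), $e_m(\gs_*(q))\geq[n,q]$ for each section $\gs\colon 2^n\to 2^m$. With (\ref{pibound}), this gives $e_m\pi_m([n,q])\geq[n,q]$ for all $m\geq n$. The elements $[n,q]$ are dense, so Proposition~\ref{approximation} provides a frame on $D$.

Let $h$ be tame, let $e_{\bar u}$ be one of its branch maps, and let $N$ be a narrow model containing all of the above. Take any $z\in E_d$ and put $w=(z\leftrightarrow\rho_N(z))$, so that $\rho_N(w)=1$. The maps of the array are tame. Hence (\ref{pibound}) gives $\rho_N\pi_m([n,\bar s_*(w)])=1$ for all $\bar s$ and all $m\geq n$, and so $\rho_N([n,\bar s_*(w)])=1$. By (\ref{branch}) and the tameness of $h$, the element $\rho_N(e_{\bar u}(w))$ is above every $\|\bar u\res n=\bar s\|$. Thus it is the unit of $A\res c$. This means that
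$$\rho_Ne_{\bar u}(z)=\rho_Ne_{\bar u}\rho_N(z)=e_{\bar u}\rho_N(z),$$
where the last equality holds since $e_{\bar u}\rho_N(z)\in N$.
\end{proof}

\noindent For $\gb\leq\gk$, a tame map from $D$ to a $\gb$-structure is \emph{$\gb$-correct} if all its branch maps are $\gb$-morphisms.

\begin{proposition}
\label{persistence}
If $h\colon D\to A$ is $\gb$-correct and $k\colon A\to A'$ is a $\gb$-morphism, then $k\circ h$ is $\gb$-correct.
\end{proposition}

\begin{proof}
Otherwise, by Proposition~\ref{tamebranches}, some branch map $e_{\bar u}$ of $k\circ h$ is a $\gamma$-morphism and not a $(\gamma+1)$-morphism, for some $\gamma<\gb$. Take a violation: a witness $g$ for a colored test $\tau$ at $e_{\bar u}(\bar a)$, below $c\leq e_{\bar u}(\lnot\tau^{E_d}(\bar a))$. Restrict $\bar u$ to $c$. Let $S$ consist of the entries of $\bar a$ and the element $\lnot\tau^{E_d}(\bar a)$. Let $\bar t$ list all elements $h([n,\bar s_*(z)])$ with $z\in S$.

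Choose a small $\gamma$-substructure $Z^*$ of $A'\res c$ containing $k(\bar t)\land c$, the entries of the names $\bar u$, and the range of $g$. Equip the test $\langle Z^*,k(\bar t)\land c\rangle$ with the $g$-image of the list of $\tau$. This colored test has nonzero value at $k(\bar t)$, so it has a witness $g^*\colon Z^*\to A\res a$ at $\bar t$. The tuple $\bar v=g^*(\bar u)$ is forced to be increasing. By (\ref{branch}), the branch map $e_{\bar v}$ of $h$ agrees with $g^*\circ e_{\bar u}$ on $S$. So $g^*\circ g$ is a violation for $e_{\bar v}$, contradicting the correctness of $h$.
\end{proof}

\begin{proposition}
\label{stretch}
There is a $\gk$-correct map from $D$ to an object.
\end{proposition}

\begin{proof}
Run the construction of Proposition~\ref{existence} for $\gb=\gk$, starting with the one-stage tower $D$. I claim that one can keep the inclusion of $D$ in each marked stage correct at the level of that stage. The construction produces marked stages in four ways.
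\begin{itemize}
\item A stage is marked with level $0$. Proposition~\ref{tamebranches} applies.
\item A stage of level $\gamma$ is the target of a $\gamma$-morphism from the previous stage. Proposition~\ref{persistence} applies.
\item A stage of level $\gb'$ comes from Proposition~\ref{unions}. For each $\gamma<\gb'$ it receives a $(\gamma+1)$-morphism from an earlier marked stage, and Proposition~\ref{persistence} applies.
\item A closed $\gamma$-structure $C$ is expanded to level $\gamma+1$. If some earlier stage has level greater than $\gamma$, proceed as before and use Proposition~\ref{persistence}.
\end{itemize}
In the remaining case of the last item, any expansion of $C$ keeps the tower marked. Apply Proposition~\ref{compactness} to the set of all branch maps into restrictions of $C$; they are $\gamma$-morphisms by the correctness at level $\gamma$. The hypothesis of that proposition holds. Given finitely many tuples of names, pass to a condition deciding the order and equality of their entries. Below it, they are subtuples of a single increasing tuple $\bar u$, and their branch maps have the form $e_{\bar u}\circ\gs_*$.

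In the end, take a substructure of the last stage which has size at most $\gk$ and contains $D$. By (\ref{branch}) and cancellation, the inclusion of $D$ in it is $\gk$-correct.
\end{proof}

\section{Conclusion of the argument}

\begin{definition}
$\mathbb{P}$ is the poset of finite chains $A_0\to A_1\to\dots\to A_n$ of objects and morphisms, ordered by end extension.
\end{definition}

\noindent A generic filter $G\subset\mathbb{P}$ gives an infinite chain $\langle A_n\colon n\in\gw\rangle$. Let $G_n$ be the set of elements of $A_n$ which are sent to $1$ in some later $A_m$. Restriction maps are morphisms, so a density argument shows that $G_n$ is generic over $V$. For an object $A$, put
$$\Gamma_A=\{f^{-1}G_n\colon n\in\gw\text{ and }f\colon A\to A_n\text{ is a morphism}\},$$
and let $\Gamma$ be the map $A\mapsto\Gamma_A$. A set is \emph{definable from} $g\in\Gamma_A$ if it is definable in $V[G]$ from $g$, $\Gamma$, and a parameter in $V$. By reflection, such sets are exactly the values $t(g)$ of \emph{terms} $t\in V$, which specify a rank, a formula, and a parameter. Any finitely many filters from the sets $\Gamma_A$ are definable from a single $G_n$.

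Let $W$ be the class of sets which are hereditarily definable from such filters. The usual argument for HOD \cite[Chapter 13]{jech} shows that $W$ is a model of ZF. It contains $\Gamma$ and includes every $V[G_n]$.

\begin{proposition}
\label{homogeneity}
For each object $A$ and each formula $\phi(g)$ with parameters $\Gamma$ and $v\in V$, there is $a\in A$ such that in every $\mathbb{P}$-extension, for all $g\in\Gamma_A$, $\phi(g)$ holds if and only if $a\in g$. For a fixed formula, the map $v\mapsto a$ is definable in $V$.
\end{proposition}

\begin{proof}
Say that a morphism $f\colon A\to X$ is positive if the one-term chain $\langle X\rangle$ forces $\phi(f^{-1}G_0)$, and negative if it forces the negation. Neither $V[G]$ nor $\Gamma$ changes when an initial segment of the generic chain is deleted. Hence both properties persist when $f$ is followed by another morphism. For the same reason, every $g\in\Gamma_A$ has the form $f^{-1}G_n$ with $f$ positive or negative, according to the truth of $\phi(g)$. In this situation, $\supp(f)\in g$.

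A positive morphism and a negative morphism have disjoint supports. Otherwise their restrictions to the meet of the supports are injective, and Proposition~\ref{amalgamation} yields a morphism which is both positive and negative. Let $a$ be the join of the supports of the positive morphisms.
\end{proof}

\noindent Say that $A$ \emph{forces} $\phi$ if $a=1$. If $\phi(G_n)$ is true, then every sufficiently late $A_m$ forces $\phi$ to hold of the pullback of its filter to $A_n$.

Proposition~\ref{homogeneity} shows that a set of ordinals definable from $g$ belongs to the c.c.c.\ extension $V[g]$. So $W$ has the same cardinals as $V$. Each well-orderable set of reals in $W$ is a subset of some $V[G_n]$, and therefore it injects into $\gk$.

For any object $A$, form the tower $A,\ A^2,\ A^4,\dots$ with the diagonal embeddings. Its limit stage adds a Cohen real over the $A$-extension. By ($*$) and density, no $V[G_n]$ contains all reals of $W$. Thus $\cantor$ is not well-orderable in $W$, and item (2) of Theorem~\ref{maintheorem} will follow from item (3).

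\begin{proposition}
$W$ satisfies $\mathrm{DC}_\gk$.
\end{proposition}

\begin{proof}
Suppose not. Then some object $K$ forces that two given terms define a set $S$ and a relation $R$ with the following properties in $W$. Every sequence in $S^{<\gk}$ has an $R$-successor in $S$, but there is no $\gk$-sequence in which each entry is an $R$-successor of the sequence of earlier entries.

Build a marked tower starting at $K$, with stages of size at most $\gk$, together with marked objects $K_\xi$ and terms $t_\xi$ for $\xi<\gk$. The requirement is that $K_\xi$ forces $t_\xi(g)$ to be an $R$-successor of $s_\xi=\langle t_\eta(g\cap K_\eta)\colon\eta<\xi\rangle$.

At step $\xi$, use ($*$) to make the last stage an object $A$. The sequence of earlier terms is in $V$, so $A$ forces that $s_\xi$ is in $W$ and has a successor. Suppose that there is a term which gives a successor whenever $b\in g$; initially, $b=0$. If $b\neq 1$, consider a generic chain starting with $A\res\lnot b$. It provides a morphism $f\colon A\to X$ with $\supp(f)\leq\lnot b$ and a term which $X$ forces to give a successor. Add the padding of $f$ to the tower. A definition by cases gives a term which works for $b\lor\supp(f)$. Repeat, at limits using ($*$), the join of the elements $b$, and a definition by cases. By c.c.c., $b=1$ after countably many repetitions. This gives $K_\xi$ and $t_\xi$.

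After $\gk$ steps, apply ($*$) once more. In a generic extension whose chain starts with the resulting object, the values of the terms $t_\xi$ form a sequence in $W$ of the forbidden kind.
\end{proof}

\begin{proposition}
$W$ satisfies BPI.
\end{proposition}

\begin{proof}
Let $C\in W$ be a nontrivial Boolean algebra, definable from some $g_0\in\Gamma_K$. A well-ordering of a large enough set of terms in $V$ induces a well-ordering of the subsets of $C$ definable from $g_0$. Recursion along it produces a filter $F$ which is maximal among the proper filters on $C$ definable from $g_0$. Clearly $F\in W$. I claim that it is an ultrafilter.

If not, there are an object $A$, a morphism $k\colon K\to A$, and a term $t$ such that $A$ forces the following. The definitions of $C$ and $F$, evaluated at $k^{-1}g$, give a Boolean algebra and a filter maximal among its proper filters definable from $k^{-1}g$. Moreover, $t(g)$ is an element of that algebra, and neither $t(g)$ nor its complement is in the filter.

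Fix a nonzero $p\in A$ and $\eps\in 2$. In an extension whose chain starts with $A\res p$, there is $g\in\Gamma_A$ containing $p$. Consider the filter generated by $F(k^{-1}g)$ and the elements
$$t(g')^\eps\quad\text{for }g'\in\Gamma_A\text{ with }p\in g'\text{ and }k^{-1}g'=k^{-1}g.$$
It is definable from $k^{-1}g$ and strictly larger than $F(k^{-1}g)$, so it is improper. Finitely many filters $g'$ witness this. Going far enough along the chain, one obtains an object $X_{p\eps}$ and a nonempty finite set $F_{p\eps}$ of morphisms from $A$ to it, all sending $p$ to $1$. The object $X_{p\eps}$ forces that the pullbacks $g'$ of its filter along these morphisms have a common value of $k^{-1}g'$, and that the meet of the elements $t(g')^\eps$ is zero modulo $F(k^{-1}g')$.

By Proposition~\ref{ramsey}, the associated problem is not solvable. After passing to a restriction and a substructure, there is an object $Y$ with finitely many instances which are forced to be active and jointly unsatisfiable. Take an extension whose chain starts with $Y$. The sets mentioned in these instances are finitely many filters $g'\in\Gamma_A$. Group them according to the value of $k^{-1}g'$. For each group, choose an atom of the finite subalgebra of $C(k^{-1}g')/F(k^{-1}g')$ generated by the elements $t(g')$. Give $g'$ color $1$ if the atom is below $t(g')$, and color $0$ otherwise.

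Each instance lies within a single group. If all its filters got the forbidden color $\eps$, the chosen atom would be below a meet which is zero. So all the instances are satisfied, a contradiction.
\end{proof}

It remains to prove item (3) of Theorem~\ref{maintheorem}. Suppose that some $K=A_n$ forces that given terms define a counterexample $B$, $f\colon B^d\to 2^\nu$. Since $B$ is not well-orderable, it has an element outside $V[G_n]$. So there are a morphism $k\colon K\to X$ and a name $x\in X^\gw$ such that $X$ forces the value of $x$ to be in $B(k^{-1}g)\setminus V[k^{-1}g]$. Replacing $K$ with $K\res\supp(k)$, assume that $k$ is injective. Propositions~\ref{arrays} and \ref{stretch} give an array and a $\gk$-correct map $h\colon D\to Y$ to an object.

Work in an extension whose chain starts with $Y$. The filter $h^{-1}G_0$ gives a generic filter $H\subset Q$ which belongs to $W$. Every increasing tuple $\bar u$ of reals in $W$ has a name in some $A_m$, and for large $m$ this name is forced to be increasing. By Proposition~\ref{persistence}, its branch map is a morphism. Therefore
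$$H_{\bar u}\in\Gamma_{E_{|\bar u|}}\quad\text{for every increasing tuple }\bar u\in W.$$
All these filters have the same pullback $g_0\in\Gamma_K$. Evaluate $B$ and $f$ at $g_0$; they form a counterexample to (3).

For $u\in\cantor\cap W$, let $T(u)$ be the value of $x$ under the pullback of $H_u$ to $X$. The function $T$ belongs to $W$ and is continuous. Its values lie in $B$ by the choice of $X$. It is injective because the two images of $x$ in $E_2$ are forced to be distinct. So in $W$, $T$ is a homeomorphism of $\cantor$ onto a perfect set $P\subseteq B$.

Finally, fix a permutation $\pi$ of $d$ and an ordinal $\xi<\nu$. For increasing $d$-tuples $\bar u$, the equality
$$f(T(u_{\pi(0)}),\dots,T(u_{\pi(d-1)}))(\xi)=1$$
is a single statement about $H_{\bar u}$, whose other parameters are $\Gamma$ and elements of $V$. By Proposition~\ref{homogeneity}, it is equivalent to $z\in H_{\bar u}$ for a fixed $z\in E_d$, which is a clopen condition on $\bar u$. Hence $f$ is continuous on the injective $d$-tuples from $P$. This contradiction completes the proof of Theorem~\ref{maintheorem}.

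\end{document}
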